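\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Proj}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cMbar}{\overline{\mathcal M}}
\newcommand{\Mbar}{\overline M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\hH}{\widehat H}
\newcommand{\unit}{\mathbf 1}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vir}{Vir}

\title[Formal Teichm\"uller Modular Forms and Sewing]{On the Convergence of Formal Teichm\"uller Modular Forms and the Sewing of Chiral Conformal Field Theories}
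\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a self-dual vertex operator algebra. Its genus-$g$ partition function is a formal power series in $g$ sewing parameters. The sewing principle of Sonoda and Moore--Seiberg predicts that if the one-point functions of $V$ on the torus are modular, then these series converge and are modular invariant in every genus. This has been known when $V$ is rational and $C_2$-cofinite. We prove it without either hypothesis. The main step is an automatic convergence theorem on the moduli space of stable curves: every formal section of a vector bundle along the union of the one-dimensional boundary strata is the expansion of a global algebraic section.
\end{abstract}

\maketitle

\section{Introduction}

Let $V=\bigoplus_{m\ge0}V_m$ be a non-zero vertex operator algebra of central charge $c$, with $\dim V_m<\infty$ for all $m$. Suppose that $V$ has a non-degenerate invariant bilinear form $(\cdot,\cdot)$. The genus-$g$ partition function of $V$ is:
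\begin{equation}\label{eq:Zg}
Z_g(V)=\sum_{m_1,\dots,m_g\ge0}t_1^{m_1}\cdots t_g^{m_g}\sum_{b_1,\dots,b_g}
\big(\unit,\,Y(b_1,x_1)Y(b_1^\vee,y_1)\cdots Y(b_g,x_g)Y(b_g^\vee,y_g)\unit\big)
\end{equation}
where $b_i$ runs over a basis of $V_{m_i}$ and $b_i^\vee$ over the dual basis. This is a formal power series in $t_1,\dots,t_g$ whose coefficients are rational functions of the $x_i$ and $y_i$. It is attached to the curve obtained from $\Proj^1$ by the identifications $(z-x_i)(z'-y_i)=t_i$. The axioms for $V$ say nothing explicit about whether it converges, or about how its values on two presentations of the same curve are related.

The sewing principle of Sonoda \cite{Sonoda} and Moore--Seiberg \cite{MS} asserts that a conformal field theory is consistent on all surfaces as soon as its four-point functions on the sphere are crossing symmetric and its one-point functions on the torus are modular. The usual argument connects any two pants decompositions by elementary moves \cite{HT}. It takes for granted that the sewing series converge. For a vertex operator algebra crossing symmetry is automatic, so the problem is to derive convergence and modular invariance in all genera from the following two conditions:
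\begin{description}
\item[Self-Duality] $V$ has a non-degenerate invariant bilinear form in the sense of \cite{FHL};
\item[Genus-One Modularity] $c$ is an even integer and, for each $v\in V$ of weight $k$ in Zhu's square-bracket grading \cite{Zhu}, the series $\eta(\tau)^c\,\Tr_V o(v)q^{L_0-c/24}$ is the $q$-expansion of a modular form of weight $k+c/2$ for $\mathrm{SL}_2(\Z)$.
\end{description}
Here $o(v)$ is the zero mode of $v$. For $v=\unit$ we get a modular form of weight $c/2$ which does not vanish at $\tau=i$, so $c$ is a non-negative multiple of $8$. We write $W$ for the $(c/8)$th tensor power of the $E_8$ lattice vertex operator algebra, and $\lambda$ for the determinant of the Hodge bundle.

\begin{theorem}\label{thm:main}
Let $V$ satisfy Self-Duality and Genus-One Modularity, and let $g\ge2$.
\begin{enumerate}
\item If the $2g$ discs with centres $x_i,y_i$ and radii $r_i,r_i'$ are disjoint, then $Z_g(V)$ converges absolutely on the polydisc $|t_i|<r_ir_i'$.
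\item There are Teichm\"uller modular forms $F_g(V),F_g(W)\in H^0(\cMbar_g,\lambda^{c/2})$, the second depending only on $c$, such that $Z_g(V)/Z_g(W)$ is the pull-back of the rational function $F_g(V)/F_g(W)$ to the family of sewn curves.
\end{enumerate}
\end{theorem}

Dividing by $Z_g(W)$ cancels the conformal anomaly. We prove Theorem~\ref{thm:main} in \S\ref{sec:voa}, along with the corresponding statement for $n$-point functions and arbitrary pants decompositions. One consequence is the following finiteness property, of the kind assumed in computations for hypothetical extremal theories \cite{GY}.

\begin{corollary}
For each $g\ge2$ and each $c$ there is an integer $N$ such that, for $V$ of central charge $c$ as in Theorem~\ref{thm:main}, the series $Z_g(V)$ is determined by its terms of degree at most $N$ in $t_1,\dots,t_g$.
\end{corollary}

\begin{proof}
Filter the finite-dimensional space $H^0(\cMbar_g,\lambda^{c/2})$ by the order of vanishing in $t$. The sewn curves fill an open subset of $\cMbar_g$, so the filtration is separated and therefore reaches zero.
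\end{proof}

Behind Theorem~\ref{thm:main} is a statement about moduli spaces alone. Let $d=3g-3+n$, and let $\Sigma\subset\cMbar_{g,n}$ be the locus of curves with at least $d-1$ nodes. This is a union of images of $\cMbar_{0,4}$ and $\cMbar_{1,1}$. A formal section of a vector bundle along $\Sigma$ consists of a formal power series in the $d$ sewing parameters of each maximally degenerate curve. These series are required to be compatible, one coefficient at a time, under the elementary moves on four-holed spheres and one-holed tori. No growth condition is imposed. When the bundle is a power of $\lambda$, one may call such a section a formal Teichm\"uller modular form.

\begin{theorem}\label{thm:formal}
Let $d\ge2$, and let $Y$ be either $\Sigma$ or the whole boundary of $\cMbar_{g,n}$. Let $E$ be a vector bundle on $\cMbar_{g,n}$. Every formal section of $E$ along $Y$ is the expansion of a unique global section of $E$. In particular it converges.
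\end{theorem}

Let us compare these results with earlier work. Convergence of sewing was proved in genus one by Zhu \cite{Zhu} and Huang \cite{Huang}, and in all genera by Gui \cite{Gui}. These proofs use $C_2$-cofiniteness to produce differential equations with regular singularities. The formal theory of sewing goes back to Tsuchiya--Ueno--Yamada \cite{TUY}, and was extended to rational $C_2$-cofinite algebras by Damiolini--Gibney--Tarasca \cite{DGT1,DGT2,DGT3}. The relation between partition functions of holomorphic algebras and Teichm\"uller modular forms is due to Friedan--Shenker \cite{FS} and Codogni \cite{Codogni}. Under our hypotheses the spaces of conformal blocks of $V$ are not known to be finite-dimensional, so these methods do not apply to $V$. We use them only for the reference algebra $W$. We do not know whether our hypotheses force $V$ to be $C_2$-cofinite, and we make no claim about non-chiral theories.

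Theorem~\ref{thm:formal} is the counterpart for curves of the theorem of Bruinier--Raum \cite{BR} that symmetric formal Fourier--Jacobi series are Siegel modular forms. Pollack \cite{Pollack} has extended their theorem to other tube domains, and Fan \cite{Fan} has related it to cohomological dimension. We follow Bruinier and Raum in passing from a dimension estimate to algebraicity, and from algebraicity to convergence. The rest of the framework is the formal geometry of Hironaka--Matsumura \cite{HM} and Hartshorne \cite{Hartshorne}. The input specific to curves is a positivity property of the boundary, which we obtain from Witten--Kontsevich intersection numbers. Theorem~\ref{thm:formal} would also follow from the bounds on algebraic cohomological dimension conjectured by Looijenga and Roth--Vakil \cite{RV}. Mondello's bounds \cite{Mondello} concern Dolbeault cohomology, and do not directly control formal sections.

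The paper is arranged as follows. After fixing notation in \S\ref{sec:prelim}, we establish positivity of the boundary in \S\ref{sec:positivity} and Theorem~\ref{thm:formal} in \S\ref{sec:formal}. We recall the sewing formalism in \S\ref{sec:sewing}. The general sewing theorems are stated in \S\ref{sec:statements} and proved in \S\ref{sec:proofs}, and \S\ref{sec:voa} applies them to vertex operator algebras.

\section{Preliminaries}\label{sec:prelim}

\subsection{Moduli of Curves}
We work over $\C$. The stack $\cMbar=\cMbar_{g,n}$ is smooth and proper of dimension $d$, and its coarse space $\Mbar$ is a normal projective variety. We write $\omega$ for the canonical bundle of $\cMbar$, and $\Delta=\bigcup_i\Delta_i$ for the decomposition of the boundary into irreducible components. The boundary has normal crossings, and it is connected when $d\ge2$. We fix a very ample line bundle $A$ on $\Mbar$ and use the same letter for its pull-back to $\cMbar$.

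\subsection{Cohomological Dimension}
Let $\cd S$ be the largest $i$ such that $H^i(S,\mathcal F)\ne0$ for some quasi-coherent sheaf $\mathcal F$, and set $\cd\emptyset=-1$. A locally closed substack of $\cMbar$ has the same cohomological dimension as its coarse space. We need the following standard facts; see \cite[Chapter~III]{Hartshorne}.
\begin{itemize}
\item[(C1)] $\cd$ is invariant under finite surjective morphisms, and $\cd(S\times S')\le\cd S+\cd S'$.
\item[(C2)] $\cd S\le\dim S$, with strict inequality if $S$ is irreducible and not complete.
\item[(C3)] If $T\subset S$ is \'etale-locally the zero set of one function, then $\cd S\le\max\{\cd(S\setminus T),\,\cd T+1\}$.
\end{itemize}
Fact (C3) holds because the local cohomology sheaves along $T$ vanish in degrees greater than one.

\subsection{Formal Sections}
Let $Y\subset\cMbar$ be a closed substack with ideal $I$, and let $E$ be a vector bundle. The space of \emph{formal sections} of $E$ along $Y$ is:
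\[
\hH^0(Y,E)=\varprojlim_N H^0(\cMbar,E/I^NE).
\]
Put $E'=E^\vee\otimes\omega$. Serre duality identifies $H^0(E/I^NE)$ with the dual of $\operatorname{Ext}^d(\cO/I^N,E')$. Passing to the limit, the expansion map $H^0(\cMbar,E)\to\hH^0(Y,E)$ is dual to the map $\alpha$ in the exact sequence:
\begin{equation}\label{eq:duality}
H^{d-1}(\cMbar,E')\to H^{d-1}(\cMbar\setminus Y,E')\to H^d_Y(\cMbar,E')\xrightarrow{\ \alpha\ }H^d(\cMbar,E')\to H^d(\cMbar\setminus Y,E').
\end{equation}
This is Hartshorne's formal duality \cite[Chapter~III, \S3]{Hartshorne}.

We also use the following consequence of Artin approximation \cite{Artin}. A direct proof is given by Coates--Iritani \cite[Lemma~6.6]{CI}.

\begin{lemma}\label{lem:algebraic}
A formal power series in $\C[\![u_1,\dots,u_d]\!]$ which is a root of a non-zero polynomial with coefficients in $\C\{u_1,\dots,u_d\}$ is convergent.
\end{lemma}

\section{Positivity of the Boundary}\label{sec:positivity}

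\begin{proposition}\label{pro:positive}
Let $n\ge1$ and $d\ge2$. There exist a product $P$ of $d-2$ ample rational divisor classes, and a divisor $B=\sum_i b_i\Delta_i$ with positive integer coefficients, such that $B\cdot\Delta_i\cdot P>0$ for all $i$. In particular $B^2\cdot P>0$.
\end{proposition}

\begin{proof}
We first find $P$, and a divisor $D$ supported on $\Delta$, such that $D^2\cdot P>0$. If $g\le1$ then the boundary divisors span the rational Picard group \cite{AC}, so we can take $D$ to be ample.

Suppose that $g\ge2$, and take $D=\delta_{\rm irr}$. Consider first $n=1$. We have $\delta_{\rm irr}=\frac12\xi_*1$, where $\xi\colon\cMbar_{g-1,3}\to\cMbar_{g,1}$ glues the last two markings. By \cite{AC}:
\[
\xi^*\delta_{\rm irr}=\delta_{\rm irr}-\psi_2-\psi_3+\delta'
\]
where $\delta'$ is the sum of the boundary divisors which separate these two markings. The class $\psi_1$ is nef, so:
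\[
\int_{\cMbar_{g,1}}\delta_{\rm irr}^2\,\psi_1^{3g-4}\ \ge\ \tfrac14\langle\tau_{3g-4}\tau_0^4\rangle_{g-2}-\langle\tau_{3g-4}\tau_1\tau_0\rangle_{g-1}.
\]
Recall that $\langle\tau_{3h-2}\rangle_h=1/(24^hh!)$ for $h\ge1$ \cite{Witten,Kontsevich}, and that $\langle\tau_2\tau_0^4\rangle_0=1$. Set $u=1/(24^{g-2}(g-2)!)$. The String and Dilaton Equations give:
\[
\langle\tau_{3g-4}\tau_0^4\rangle_{g-2}=u,\qquad
\langle\tau_{3g-4}\tau_1\tau_0\rangle_{g-1}=\frac{2g-2}{24^{g-1}(g-1)!}=\frac u{12}.
\]
The integral is therefore at least $u/6>0$.

For general $n$, let $\pi_i\colon\cMbar_{g,n}\to\cMbar_{g,i}$ forget all but the first $i$ markings, and set:
\[
P_0=(\pi_1^*\psi_1)^{3g-4}\,\pi_2^*\psi_2\cdots\pi_n^*\psi_n.
\]
This is a product of $d-2$ nef classes. The class $\delta_{\rm irr}$ is pulled back along $\pi_1$, and $\psi_i$ has degree $2g-3+i>0$ on the fibres of $\cMbar_{g,i}\to\cMbar_{g,i-1}$. Hence $\delta_{\rm irr}^2\cdot P_0>0$. Adding a small rational multiple of $A$ to each factor gives $P$.

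Now consider the symmetric matrix $Q_{ij}=\Delta_i\cdot\Delta_j\cdot P$. Its off-diagonal entries are non-negative, and are positive when $\Delta_i$ meets $\Delta_j$. Since $\Delta$ is connected, the Perron--Frobenius theorem applies to $Q$ plus a large multiple of the identity. Thus the largest eigenvalue of $Q$ has an eigenvector $(b_i)$ with positive entries. That eigenvalue is positive because $D^2\cdot P>0$, and so $\sum_jQ_{ij}b_j>0$ for all $i$. These inequalities persist when we perturb $(b_i)$ to a rational vector and clear denominators.
\end{proof}

\section{Convergence of Formal Sections}\label{sec:formal}

\subsection{Ample Line Bundles}

\begin{proposition}\label{pro:ample}
Let $n\ge1$, $d\ge2$ and $k\ge1$. The map $H^0(\cMbar,A^k)\to\hH^0(\Delta,A^k)$ is bijective.
\end{proposition}

\begin{proof}
The map is injective because $\cMbar$ is integral. Let $s\in\hH^0(\Delta,A^k)$, and let $B$ and $P$ be as in Proposition~\ref{pro:positive}.

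\subsection*{Step 1: A dimension estimate.}
We claim that $\dim\hH^0(\Delta,A^m)=O(m^d)$. Choose divisors $0=D_0<D_1<D_2<\cdots$ such that each $D_{a+1}-D_a$ is a component $\Delta_{i(a)}$, and such that every positive multiple of $B$ occurs. The ideals $\cO(-D_a)$ are cofinal with the powers of the ideal of $\Delta$. They induce a separated filtration of $\hH^0(\Delta,A^m)$ whose $a$th graded piece embeds in:
\begin{equation}\label{eq:graded}
H^0\big(\Delta_{i(a)},A^m(-D_a)\big).
\end{equation}
If this space is non-zero then $(mA-D_a)\cdot\Delta_{i(a)}\cdot P\ge0$. Write $D_a=jB+B'$ with $0\le B'<B$. There are finitely many possibilities for $B'$, so Proposition~\ref{pro:positive} gives $j=O(m)$, and hence $a=O(m)$.

Choose $N$ such that $A^N(\Delta_l)$ has a non-zero section on $\Delta_i$ for all $i$ and $l$. Each $\Delta_i$ is integral, so multiplication by these sections embeds \eqref{eq:graded} in $H^0(\Delta_{i(a)},A^{m+aN})$. For $a=O(m)$ this has dimension $O(m^{d-1})$. The claim follows.

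\subsection*{Step 2: The section is algebraic.}
Consider the linear map:
\[
\bigoplus_{j=0}^mH^0\big(\cMbar,A^{k(2m-j)}\big)\longrightarrow\hH^0(\Delta,A^{2km}),\qquad(a_j)\longmapsto\sum_ja_js^j.
\]
The dimension of the source grows like $m^{d+1}$. By Step 1 the map has a kernel when $m$ is large. Thus $s$ satisfies a non-trivial polynomial equation whose coefficients are global sections.

\subsection*{Step 3: The section converges.}
Let $x$ be a point of $\Delta$ in an \'etale chart. By Step 2 and Lemma~\ref{lem:algebraic}, the Taylor series of $s$ at $x$ converges to a holomorphic section $s_x$ on a polydisc. We may assume that $\Delta$ is a union of coordinate hyperplanes there. For each $N$, the sections $s$ and $s_x$ agree near $x$ on the divisor $N\Delta$. This divisor has no embedded components, and all its branches in the polydisc pass through $x$. So they agree on $N\Delta$ throughout the polydisc.

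It follows that the $s_x$ have the same germs at common points of $\Delta$. They glue to a holomorphic section of $A^k$ on a neighbourhood $U$ of the boundary in $\Mbar$. As the boundary is connected, we may take $U$ to be connected.

\subsection*{Step 4: The section is rational.}
Divide $s$ by a non-zero global section of $A^k$ to get a meromorphic function $f$ on $U$. It is algebraic over the function field $K$ of $\Mbar$. Let $\pi\colon X\to\Mbar$ be the normalization of $\Mbar$ in $K(f)$, and let $e$ be its degree.

The function $f$ defines a section of $\pi$ over the complement of a proper analytic subset of $U$. This section extends over $U$, because $\pi$ is finite and $U$ is normal. Its image is a closed analytic subset of full dimension in the normal space $\pi^{-1}(U)$, and so is a connected component. Replace $B$ by a multiple which descends to a Cartier divisor on $\Mbar$. Then $\pi^*B=B_1+B_2$, where $B_1$ and $B_2$ are Cartier divisors with disjoint supports and $\pi_*B_1=B$. The projection formula gives:
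\[
B_1^2\cdot\pi^*P=B^2\cdot P>0,\qquad B_1\cdot B_2\cdot\pi^*P=0,\qquad B_2^2\cdot\pi^*P=(e-1)\,B^2\cdot P.
\]
The Hodge index theorem forces $e=1$. Thus $f\in K$.

\subsection*{Step 5: The section has no poles.}
We now know that $s$ is a rational section which is regular near $\Delta$. A component of its polar divisor would be a complete subvariety of dimension $d-1\ge1$ in the coarse space $M_{g,n}$. For $g\le1$ this is impossible, as $M_{g,n}$ is affine. For $g\ge2$, complete subvarieties of $M_g$ have dimension at most $g-2$ by a theorem of Diaz \cite{Diaz}. The map $M_{g,n}\to M_{g,1}$ is affine, so complete subvarieties of $M_{g,n}$ have dimension at most $g-1<d-1$. Hence $s$ is regular everywhere.
\end{proof}

\begin{corollary}\label{cor:cd}
If $d\ge2$ then $\cd\cM_{g,n}\le d-2$.
\end{corollary}

\begin{proof}
Suppose first that $n\ge1$. For $k\gg0$ the group $H^{d-1}(\cMbar,\omega\otimes A^{-k})$ vanishes, being dual to $H^1(\cMbar,A^k)$. Proposition~\ref{pro:ample} and \eqref{eq:duality} then give $H^{d-1}(M_{g,n},\omega_0\otimes A^{-k})=0$, where $\omega_0$ is the push-forward of $\omega$ to the coarse space.

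The sheaf $\omega_0$ has full support. So if $\mathcal F$ is a non-zero coherent sheaf on $M_{g,n}$ then $\mathcal Hom(\omega_0,\mathcal F)\ne0$, and there are non-zero maps $\omega_0\otimes A^{-k}\to\mathcal F$ for all large $k$. By the ascending chain condition, $\mathcal F$ has a finite filtration whose graded pieces are quotients of sheaves $\omega_0\otimes A^{-k}$ with $k$ large. The functor $H^{d-1}(M_{g,n},-)$ is right exact by (C2), so it vanishes on $\mathcal F$.

For $n=0$, let $\pi\colon\cM_{g,1}\to\cM_g$ be the universal curve and put $a=\cd\cM_g$. The Leray spectral sequence gives $H^{a+1}(\pi^*\mathcal F\otimes\omega_\pi)=H^a(\mathcal F)$. Hence $a\le\cd\cM_{g,1}-1\le3g-5$.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:formal}}
By \eqref{eq:duality} it suffices to show that $\cd(\cMbar\setminus Y)\le d-2$. For $Y=\Delta$ this is Corollary~\ref{cor:cd}. For $Y=\Sigma$, let $S_j\subset\cMbar\setminus\Sigma$ be the locus of curves with at least $j$ nodes. We prove that $\cd S_j\le d-j-2$ by descending induction on $j$, starting from $S_{d-1}=\emptyset$.

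Let $j\le d-2$. Each connected component of $S_j\setminus S_{j+1}$ is finitely covered by a product of spaces $\cM_{h,m}$ of total dimension $d-j\ge2$. If some factor has dimension at least two, then the product has cohomological dimension at most $d-j-2$ by Corollary~\ref{cor:cd}, (C1) and (C2). Otherwise all factors have affine coarse spaces, and the same bound holds.

In a chart where $\Delta=\{u_1\cdots u_r=0\}$, the locus $S_{j+1}$ is the zero set in $S_j$ of the elementary symmetric polynomial of degree $r-j$ in $u_1,\dots,u_r$. So (C3) completes the induction. The case $j=0$ is the required bound. \qed

\section{The Sewing Formalism}\label{sec:sewing}

From now on $n\ge1$, and $c$ is a fixed non-negative multiple of $8$. General references for this section are \cite{FBZ,TUY,DGT1,DGT2}.

\subsection{Formal Co-ordinates}
Let $G$ be the group of changes of a formal co-ordinate $z$. Let $\cMbar^\sharp_{g,n}\to\cMbar_{g,n}$ be the $G^n$-torsor of formal co-ordinates at the markings. Regluing the formal disc at the $i$th marking by the vector field $-z^{k+1}\partial_z$ defines a vector field $\partial_k^{(i)}$ on $\cMbar^\sharp_{g,n}$, for each $k\in\Z$. Those with $k\ge0$ generate the action of $G^n$. Our sign convention is that a function with $\partial_0^{(i)}f=mf$ is multiplied by $a^{-m}$ when the $i$th co-ordinate is multiplied by $a$.

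\subsection{Sewing of Curves}
Let $\cB\to\cMbar_{g,n}$ be a gluing map which creates one node. Thus $\cB$ is either $\cMbar_{g-1,n+2}$ or a product of two moduli stacks. We call the two glued markings \emph{internal} and the others \emph{external}. Let $\cB^\sharp$ be the torsor of co-ordinates at all $n+2$ markings. We write $z,z'$ for the internal co-ordinates and $\partial_k,\partial'_k$ for the corresponding vector fields.

Over a ring $R$ containing a nilpotent element $t$, one can replace the two internal discs by the neck $R[\![z,z']\!]/(zz'-t)$. The neck is attached through its natural maps to $R(\!(z)\!)$ and $R(\!(z')\!)$. This defines the \emph{sewing map}:
\[
\sigma\colon\cB^\sharp\times\operatorname{Spf}\C[\![t]\!]\longrightarrow\cMbar^\sharp_{g,n}.
\]
It commutes with regluing at the external markings. Sewings at different nodes commute with each other.

Let $\fN$ be the formal neighbourhood of $\cB$ in $\cMbar_{g,n}$. \'Etale-locally this is the completion of $\cMbar_{g,n}$ along one branch of $\Delta$. The map $\sigma$ factors through the torsor $\fN^\sharp\to\fN$ of external co-ordinates. A choice of co-ordinates over a chart $U$ of $\cB$ identifies $U\times\operatorname{Spf}\C[\![t]\!]$ with a chart of $\fN$.

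\begin{lemma}\label{lem:vertical}
Functions pulled back from $\fN^\sharp$ along $\sigma$ are annihilated by:
\begin{equation}\label{eq:vertical}
\partial_0-t\partial_t,\qquad\partial_0'-t\partial_t,\qquad\partial_k-t^k\partial'_{-k},\qquad\partial'_k-t^k\partial_{-k}\qquad(k\ge1).
\end{equation}
\end{lemma}

\begin{proof}
The sewn curve is unchanged by $(z,t)\mapsto(az,at)$ and by $(z',t)\mapsto(az',at)$. This accounts for the first two vector fields. The derivation $z^k(z'\partial_{z'}-z\partial_z)$ of the neck induces $-z^{k+1}\partial_z$ on $R(\!(z)\!)$ and $t^kz'^{\,1-k}\partial_{z'}$ on $R(\!(z')\!)$. The regluing defined by $\partial_k-t^k\partial'_{-k}$ therefore comes from an automorphism of the neck, and gives a trivial deformation of the sewn curve. The last case is symmetric.
\end{proof}

\subsection{The Reference Theory}
An \emph{admissible module} is a Virasoro module $V=\bigoplus_{m\ge0}V_m$ of central charge $c$, with $L_0=m$ on $V_m$ and $\dim V_m<\infty$, together with a non-degenerate symmetric bilinear form for which $L_k$ is adjoint to $L_{-k}$. The operators $L_k$, $k\ge0$, integrate to an action of $G$ on $V$. Let $\Omega_m\in V_m\otimes V_m$ be inverse to the form, and put $\Omega(t)=\sum_mt^m\Omega_m$. Adjointness gives:
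\begin{equation}\label{eq:casimir}
(L_0\otimes1)\,\Omega(t)=t\partial_t\Omega(t),\qquad(L_k\otimes1)\,\Omega(t)=t^k(1\otimes L_{-k})\,\Omega(t)\quad(k\ge1)
\end{equation}
and likewise with the two factors exchanged.

The algebra $W$ from the Introduction, with $(\unit,\unit)=1$, is an admissible module. It is rational and $C_2$-cofinite, and it is its own only simple module. Let $\cL$ be the sheaf of coinvariants on $\cMbar_{g,n}$ with $W$ at each marking. Its pull-back to $\cMbar^\sharp_{g,n}$ is a quotient of $W^{\otimes n}\otimes\cO$, and we write $\Psi^W(w)$ for the image of $w\in W^{\otimes n}$. Objects on $\cB$ carry a subscript $\cB$; when $\cB$ is a product they are external tensor products. We use the following known results.

\begin{theorem}[Tsuchiya--Ueno--Yamada \cite{TUY}, Damiolini--Gibney--Tarasca \cite{DGT1,DGT2,DGT3}, Gui \cite{Gui}]\label{thm:W}\
\begin{enumerate}
\item The sheaf $\cL$ is a line bundle. Inserting the vacuum makes it compatible with forgetful maps, and for $g\ge2$ it is the pull-back of $\lambda^{c/2}$. On $\cMbar^\sharp_{g,n}$ it carries actions of $S_n$, $G^n$ and $\Vir^n$ for which $\Psi^W$ is equivariant. The element $L_k$ at the $i$th marking acts as a first-order operator with symbol $\partial_k^{(i)}$.
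\item For each gluing map there is an isomorphism $\iota\colon\sigma^*\cL\to\cL_\cB[\![t]\!]$ such that:
\[
\iota\big(\sigma^*\Psi^W(w)\big)=\Psi^W_\cB\big(w\otimes\Omega(t)\big).
\]
\item Let $C_0$ be a smooth, possibly disconnected, pointed curve with holomorphic co-ordinates at its markings. Select $l$ pairs of markings. Suppose that their co-ordinates identify disjoint neighbourhoods, containing no other markings, with discs of radii $r_i,r'_i$. Then for any conformal block $\phi$ of $W$ on $C_0$, the series $\phi(w\otimes\Omega(t_1)\otimes\cdots\otimes\Omega(t_l))$ converges absolutely for $|t_i|<r_ir'_i$.
\end{enumerate}
\end{theorem}

Part (2) is often stated only over the locus of smooth curves in $\cB$. That locus is dense, so the formula defines a map over all of $\cB$. At $t=0$ the map inserts two vacua, so it is surjective and hence an isomorphism. In part (3) one can insert vacua to ensure that each component has an unsewn marking.

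The sections $\Psi^W(w)$ generate $\cL$, so the formula in (2) determines $\iota$. It follows that $\iota$ is equivariant for $G$ and $\Vir$ at the external markings. It also follows that the isomorphism obtained by sewing several nodes does not depend on their order.

\section{Sewing in All Genera: Statements}\label{sec:statements}

Fix an admissible module $V$.

\begin{definition}
A \emph{weak correlator} of type $(g,n)$ is a linear map
\[
\Psi\colon V^{\otimes n}\to H^0(\cMbar^\sharp_{g,n},\cL)
\]
which is equivariant for $S_n$ and $G^n$. It is a \emph{correlator} if it is also equivariant for $\Vir^n$. Given correlators on the factors of $\cB$, the \emph{sewing identity} for $\Psi$ along $\cB$ is:
\begin{equation}\label{eq:sewing}
\iota\big(\sigma^*\Psi(v)\big)=\Psi_\cB\big(v\otimes\Omega(t)\big)\qquad\text{for all $v\in V^{\otimes n}$.}
\end{equation}
\end{definition}

The subspace $(V_0\oplus\cdots\oplus V_m)^{\otimes n}$ is a finite-dimensional representation of $G^n$, and so defines a vector bundle $\mathcal V_m$ on $\cMbar_{g,n}$. A $G^n$-equivariant map $\Psi$ is the same as a compatible system of global sections of the vector bundles $E_m=\mathcal V_m^\vee\otimes\cL$.

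\begin{theorem}\label{thm:existence}
Suppose given correlators $\Psi_{0,3}$, $\Psi_{0,4}$ and $\Psi_{1,1}$ which satisfy the sewing identity at the boundary points of $\cMbar_{0,4}$ and $\cMbar_{1,1}$. They extend uniquely to a system of correlators $\Psi_{g,n}$, for all stable $(g,n)$ with $n\ge1$, which satisfies the sewing identity along every gluing map.
\end{theorem}

\begin{theorem}\label{thm:convergence}
Let $\{\Psi_{g,n}\}$ be as in Theorem~\ref{thm:existence}, and let $C_0$ be as in Theorem~\ref{thm:W}(3). Assume that the components of $C_0$ are stable, and that the sewn curve is connected of type $(g,n)$ with $n\ge1$. Let $\Psi_{C_0}$ be the product of the correlators of the components, with values in the line $\cL_{C_0}$. Then:
\begin{equation}\label{eq:series}
\Psi_{C_0}\big(v\otimes\Omega(t_1)\otimes\cdots\otimes\Omega(t_l)\big)
\end{equation}
converges absolutely for $|t_i|<r_ir'_i$. Its sum is the image of $\Psi_{g,n}(v)$, evaluated on the sewn curve, under a holomorphic family of linear maps $\cL\to\cL_{C_0}$ which depends on $V$ only through $c$.
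\end{theorem}

\section{Sewing in All Genera: Proofs}\label{sec:proofs}

\subsection{Independence of Co-ordinates}

\begin{lemma}\label{lem:descent}
Suppose given correlators on the factors of $\cB$. For each $v\in V^{\otimes n}$, the section $\iota^{-1}\Psi_\cB(v\otimes\Omega(t))$ is the pull-back of a unique section of $\cL$ on $\fN^\sharp$. These sections define a compatible system of sections of the bundles $E_m$ on $\fN$.
\end{lemma}

\begin{proof}
Work on an affine chart $\operatorname{Spf}R$ of $\fN^\sharp$ on which some $\Psi^W(w)$ generates $\cL$, the branch of $\Delta$ has an equation $\rho\in R$, and the torsor of internal co-ordinates over that branch is trivial. Put $R_0=R/(\rho)$ and $R_1=R_0\otimes\cO(G^2)$. Sewing gives a map $\sigma^*\colon R\to R_1[\![t]\!]$ which reduces to the inclusion $R_0\subset R_1$. We have $\sigma^*\rho=ut+O(t^2)$ with $u$ a unit of $R_1$. In particular $\sigma^*$ is injective, which proves uniqueness.

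For existence we must show that:
\[
f=\frac{\Psi_\cB(v\otimes\Omega(t))}{\Psi^W_\cB(w\otimes\Omega(t))}\in R_1[\![t]\!]
\]
lies in $\sigma^*R$. Replacing $\partial_k,\partial_k'$ in \eqref{eq:vertical} by the Virasoro operators at the internal markings gives first-order operators on $\cL_\cB[\![t]\!]$. By equivariance and \eqref{eq:casimir}, these annihilate both the numerator and the denominator. So the vector fields \eqref{eq:vertical} annihilate $f$.

Let $h=h_mt^m+O(t^{m+1})$ be any series annihilated by \eqref{eq:vertical}. Then:
\[
\partial_0h_m=\partial'_0h_m=mh_m,\qquad\partial_kh_m=\partial'_kh_m=0\quad(k\ge1).
\]
By Lemma~\ref{lem:vertical}, $u$ satisfies these equations with $m=1$. The group $G^2$ is connected, so $h_m/u^m$ is $G^2$-invariant and lies in $R_0$. Lift it to $a\in R$. Then $h-\sigma^*(a\rho^m)$ is divisible by $t^{m+1}$ and is again annihilated by \eqref{eq:vertical}. Iterating, and using that $R$ is $\rho$-adically complete, we get $f\in\sigma^*R$.

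The local sections glue by uniqueness. They depend $G^n$-equivariantly on $v$, because $\sigma$, $\iota$ and $\Psi_\cB$ are equivariant.
\end{proof}

Thus \eqref{eq:sewing} is an identity between sections on $\fN$, and it can be checked using any one choice of co-ordinates.

\begin{lemma}\label{lem:weak}
A weak correlator which satisfies the sewing identity along one gluing map, with correlators on the factors of $\cB$, is a correlator.
\end{lemma}

\begin{proof}
Let $L_k$ act at one of the $n$ markings. The right-hand side of \eqref{eq:sewing} is equivariant for this action, and so are $\sigma^*$ and $\iota$. Hence $\Psi(L_kv)-L_k\Psi(v)$ pulls back to zero along $\sigma$. It therefore vanishes on $\fN^\sharp$, and so on the integral stack $\cMbar^\sharp_{g,n}$.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:existence}}
We use induction on $d=3g-3+n$. The cases $d\le1$ are given. Let $d\ge2$. The factors of every $\cB\to\cMbar_{g,n}$ have dimension less than $d$, so Lemma~\ref{lem:descent} provides a section of $E_m$ on each $\fN$. The tensor $\Omega(t)$ is symmetric and correlators are equivariant under permutations, so this section does not depend on the order of the two internal markings. In any \'etale chart we therefore have a canonical formal section $s_i$ of $E_m$ along each branch $\{u_i=0\}$ of $\Delta$.

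We claim that $s_i$ and $s_j$ have the same Taylor series at each point where the two branches meet. Let $C$ be the corresponding curve. Normalize it at the two nodes, let $R$ be the universal deformation ring of the resulting pointed curve, and choose co-ordinates over $R$ at all markings. Sewing both nodes identifies $R[\![t_i,t_j]\!]$ with the universal deformation ring of $C$. By definition $s_i$ is obtained by sewing at the $i$th node. By induction, the correlators being sewn satisfy \eqref{eq:sewing} at the $j$th node. So the composite of the two isomorphisms $\iota$ takes the Taylor series of $s_i$ to:
\[
v\longmapsto\Psi_R\big(v\otimes\Omega(t_i)\otimes\Omega(t_j)\big)
\]
where $\Psi_R$ is the product of the correlators of the connected components over $R$. Neither this expression nor the composite isomorphism depends on the order of $i$ and $j$. This proves the claim.

It follows that $s_i\equiv s_j$ modulo $(u_i^N,u_j^N)$ for all $N$, as this can be tested in complete local rings. The sequence:
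\[
0\to\cO/(u_1\cdots u_r)^N\to\bigoplus_i\cO/(u_i^N)\to\bigoplus_{i<j}\cO/(u_i^N,u_j^N)
\]
is exact, so the $s_i$ glue to a formal section along $\Delta$ in the chart. Being canonical, these descend to an element of $\hH^0(\Delta,E_m)$.

By Theorem~\ref{thm:formal} this element is the expansion of a unique global section of $E_m$. Uniqueness shows that the global sections are compatible as $m$ varies, and that they are $S_n$-invariant. They define a weak correlator $\Psi_{g,n}$, which is the only one satisfying all sewing identities. By Lemma~\ref{lem:weak} it is a correlator. \qed

\subsection{The Proof of Theorem~\ref{thm:convergence}}
Analytic sewing gives a family of stable curves over the polydisc $D=\{|t_i|<r_ir'_i\}$, whose completion at the origin is the formally sewn family. Pull $\cL$ back to $D$. For $w\in W^{\otimes n}$, let $a_w$ be the series \eqref{eq:series} formed with $W$ in place of $V$. It converges on $D$ by Theorem~\ref{thm:W}(3).

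By Theorem~\ref{thm:W}(2), the identity $a_w\otimes\Psi^W(w')=a_{w'}\otimes\Psi^W(w)$ holds formally at the origin, and hence on $D$. The sections $\Psi^W(w)$ generate $\cL$ at every point. So there is a holomorphic map $\iota_D\colon\cL\to\cL_{C_0}\otimes\cO_D$ which sends $\Psi^W(w)$ to $a_w$. Its completion at the origin is the composite of the $l$ isomorphisms $\iota$.

Applying \eqref{eq:sewing} $l$ times shows that \eqref{eq:series} is the Taylor series of $\iota_D(\Psi_{g,n}(v))$. This function is holomorphic on $D$, so its Taylor series converges absolutely there. \qed

\section{Vertex Operator Algebras}\label{sec:voa}

Let $V$ satisfy Self-Duality and Genus-One Modularity. The invariant form is symmetric \cite{FHL}, so $V$ is an admissible module. We construct the three correlators required by Theorem~\ref{thm:existence}.

\subsection{Genus Zero}
We recall some standard facts from \cite{FHL,FBZ}. The series
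\[
\big(\unit,Y(v_1,z_1)\cdots Y(v_n,z_n)\unit\big)
\]
is the expansion of a rational function, which is symmetric in the pairs $(v_i,z_i)$ and M\"obius covariant. It therefore defines an $S_n$- and $G^n$-equivariant map $\phi_V\colon V^{\otimes n}\to\cO(\cM^\sharp_{0,n})$, which takes this value on $\Proj^1$ with co-ordinates $z-z_i$. If the first marking is $\infty$ with co-ordinate $1/z$, and the last is $0$ with co-ordinate $z$, then the value is:
\[
\big(v_1,Y(v_2,z_2)\cdots Y(v_{n-1},z_{n-1})v_n\big).
\]

Let $\theta$ be a rational vector field on $\Proj^1$ with poles only at $z_1,\dots,z_n\in\C$. Let $T(\theta)$ be the sum of the Virasoro operators given by its expansions in the co-ordinates $z-z_i$. The residue theorem gives the Ward identity $\phi_V(T(\theta)v)=0$ at this point of $\cM^\sharp_{0,n}$.

For $W$ we have $\Psi^W=\phi_W\,e_n$, where $e_n=\Psi^W(\unit^{\otimes n})$ generates $\cL$. We set $\Psi_{0,n}=\phi_V\,e_n$ for $n=3,4$.

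\begin{lemma}\label{lem:03}
$\Psi_{0,3}$ is a correlator.
\end{lemma}

\begin{proof}
We must show that $\Psi_{0,3}(\ell v)-\ell\,\Psi_{0,3}(v)=0$ for $\ell$ in the completion of $\Vir^3$. The group $G^3$ acts transitively on $\cM_{0,3}^\sharp$, so it is enough to check this at one point $x$, with co-ordinates $z-z_i$. The identity holds for central $\ell$ and for $\ell$ in the Lie algebra of $G^3$. Since $H^1(\Proj^1,T_{\Proj^1}(-z_1-z_2-z_3))=0$, it remains to treat $\ell=T(\theta)$.

The symbol of $T(\theta)$ vanishes at $x$, so $T(\theta)$ acts on the fibre $\cL_x$ by a scalar. This scalar is zero, by the equivariance of $\Psi^W$ and the Ward identity for $W$. On the other hand $\Psi_{0,3}(T(\theta)v)$ vanishes at $x$ by the Ward identity for $V$.
\end{proof}

Now take $n-2$ copies of $(\Proj^1;\infty,1,0)$ with co-ordinates $1/z$, $z-1$, $z$, and sew the point $0$ of each copy to the point $\infty$ of the next. The result is $\Proj^1$ with markings $\infty,1,t_1,t_1t_2,\dots,0$ and rescaled co-ordinates. Using $t^{L_0}Y(v,z)t^{-L_0}=Y(t^{L_0}v,tz)$, we find that the expansion of $\phi_V$ on this family is:
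\begin{equation}\label{eq:comb}
\big(v_1,Y(v_2,1)\,t_1^{L_0}\,Y(v_3,1)\cdots t_{n-3}^{L_0}\,Y(v_{n-1},1)v_n\big).
\end{equation}
This is exactly the series obtained by sewing the three-point functions $\phi_V$. The same formula for $W$ shows that $\iota(e_n)=e_3\otimes\cdots\otimes e_3$ on this family.

\begin{lemma}\label{lem:04}
$\Psi_{0,4}$ extends to a correlator on $\cMbar_{0,4}$ which satisfies the sewing identities.
\end{lemma}

\begin{proof}
Formula \eqref{eq:comb} with $n=4$ shows that $\Psi_{0,4}$ is regular at one boundary point and satisfies \eqref{eq:sewing} there for one choice of co-ordinates. By Lemma~\ref{lem:descent} it does so for every choice. The other boundary points follow by $S_4$-equivariance. Now apply Lemma~\ref{lem:weak}.
\end{proof}

\subsection{Genus One}
Sew the points $0$ and $\infty$ of $(\Proj^1;\infty,1,0)$ with parameter $q$, and use the co-ordinate $\log z$ at the remaining marking. This gives the Tate curve over the disc $D=\{|q|<1\}$, with fibre $E_\tau=\C^\times/q^{\Z}$ at $q=e^{2\pi i\tau}$. Let $J\in G$ be the change of co-ordinate between $\log z$ and $z-1$. It carries $V_k$ onto the space of vectors of square-bracket weight $k$. Sewing $\phi_V$ gives the trace:
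\[
T_V(v,q)=\Tr_V\,o(Jv)\,q^{L_0}.
\]
By Genus-One Modularity this converges on $D$.

The functional $T_W(\cdot,q)$ is a non-zero conformal block of $W$ for every $q\in D$ \cite{Zhu}. Thus $\Psi^W(w)=T_W(w,q)\,e(q)$ for a holomorphic generator $e(q)$ of $\cL$ over $D$, and $\iota(e(q))=e_3$. On the Tate curve we set:
\[
\Psi_{1,1}(v)=T_V(v,q)\,e(q).
\]

\begin{lemma}\label{lem:11}
This formula defines a correlator on $\cMbar_{1,1}$ which satisfies the sewing identity.
\end{lemma}

\begin{proof}
Let $v\in V_k$. The series $\eta^cq^{-c/24}T_W(\unit,q)$ is the $(c/8)$th power of the Eisenstein series of weight $4$. By Genus-One Modularity, the ratio:
\[
\Psi_{1,1}(v)/\Psi^W(\unit)=T_V(v,q)/T_W(\unit,q)
\]
is therefore a meromorphic modular form of weight $k$.

Let $\gamma\in\mathrm{SL}_2(\Z)$ have automorphy factor $j(\gamma,\tau)$. The isomorphism $E_\tau\cong E_{\gamma\tau}$ multiplies the co-ordinate $\log z$ by $j(\gamma,\tau)^{-1}$. So $G$-equivariance requires the ratio above to be multiplied by $j(\gamma,\tau)^k$, which is what we have just shown. Hence $\Psi_{1,1}$ descends to holomorphic sections of the bundles $E_m$ on $\cM_{1,1}$.

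These sections are holomorphic at $q=0$, and so are algebraic on $\cMbar_{1,1}$ by GAGA. They satisfy \eqref{eq:sewing} on the Tate curve by construction. Lemmas~\ref{lem:descent} and~\ref{lem:weak} finish the proof.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:main}}
By Lemmas~\ref{lem:03}--\ref{lem:11}, Theorems~\ref{thm:existence} and~\ref{thm:convergence} apply to $V$. We obtain correlators $\Psi_{g,n}$ whose sewing series converge in every channel. For each $n\ge3$ the sections $\Psi_{0,n}$ and $\phi_V\,e_n$ have the same expansion \eqref{eq:comb} at a point of $\cMbar_{0,n}$, so they are equal.

Let $C_0$ be $\Proj^1$ with markings $x_i,y_i$ and co-ordinates $z-x_i$, $z-y_i$, together with one more marking outside the discs. Insert $v=\unit$ at that marking. The series \eqref{eq:series} is then $Z_g(V)\,e_{2g+1}$, and part (1) follows from Theorem~\ref{thm:convergence}.

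The vacuum is $G$-invariant, so $\Psi_{g,1}(\unit)$ and $\Psi^W(\unit)$ are sections of $\cL=\lambda^{c/2}$ on $\cMbar_{g,1}$. The map $\cMbar_{g,1}\to\cMbar_g$ is the universal curve, so they descend to sections $F_g(V)$ and $F_g(W)$ of $\lambda^{c/2}$ on $\cMbar_g$. The map $\iota_D$ takes these to $Z_g(V)\,e_{2g+1}$ and $Z_g(W)\,e_{2g+1}$ respectively. Since $Z_g(W)$ has constant term $1$, part (2) follows. \qed

\end{document}
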